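# Long-Time Behavior of Multidimensional Quasilinear Hyperbolic Systems and Shock Fronts in a Channel

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study quasilinear symmetric hyperbolic systems in a channel of arbitrary dimension with periodic cross-section, where dissipation need only enter through the two ends. We prove that every strictly dissipative boundary condition yields global smooth solutions near equilibrium, decaying faster than any power of time. Nothing is assumed about multiplicities or glancing rays, and the data need only be bounded in a high norm and small in $L^2$. This carries the classical one-dimensional boundary stabilization theorem over to all dimensions, where exponential decay is in general false. It applies to subsonic gas flow with vorticity and entropy. We also prove that a normal shock in a straight duct with prescribed exit pressure is asymptotically stable, up to a shift, for the full Euler equations in two and three dimensions, whenever it satisfies Majda's uniform stability condition.

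**Key words:** quasilinear hyperbolic systems; boundary stabilization; compressible Euler equations; shock fronts; global well-posedness; polynomial stability

**MSC (2020):** Primary 35L50, 35L67, 35Q31; Secondary 35B35, 35B40, 93D15

## 1 Introduction

Let $d\ge2$, let $Y$ be a flat $(d-1)$-dimensional torus, and let $\Omega=(0,L)\times Y$ be a channel with coordinates $(x,y)$. Write $(\partial_0,\partial_1,\dots,\partial_d)=(\partial_t,\partial_x,\partial_y)$. Our first object, **Problem I**, is the symmetric hyperbolic system for $U(t,x,y)\in\mathbb R^n$,

$$\sum_{j=0}^dA_j(U)\partial_jU=F(U)\quad\text{in }(0,\infty)\times\Omega,\tag{1.1}$$

with boundary and initial conditions

$$g(U|_{x=0},U|_{x=L})=0,\qquad U(0,\cdot)=U^0.\tag{1.2}$$

The main example is the full Euler system for the pressure $p$, velocity $u$ and entropy $S$ of a gas:

$$\frac{Dp}{\rho c^2}+\operatorname{div}u=0,\qquad\rho Du+\nabla p=0,\qquad DS=0,\qquad D=\partial_t+u\cdot\nabla.\tag{1.3}$$

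The density $\rho=1/\tau$, sound speed $c$ and temperature $\vartheta$ are smooth positive functions of $(p,S)$. The internal energy $e$ obeys $de=\vartheta\,dS-p\,d\tau$.

In **Problem II**, the gas fills $(-L,L)\times Y$ and solves (1.3) on both sides of a shock $x=\varphi(t,y)$. Superscripts $-$ and $+$ refer to the upstream and downstream sides. Put

$$\mathbf n=\frac{(1,-\nabla'\varphi)}{\sqrt{1+|\nabla'\varphi|^2}},\qquad\mu=\rho^-(u^-\cdot\mathbf n-n_1\varphi_t),$$

where $\nabla'=\nabla_y$. The Rankine–Hugoniot conditions are

$$\begin{gathered}u^+=u^--\mu(\tau^--\tau^+)\mathbf n,\qquad p^+-p^-=\mu^2(\tau^--\tau^+),\\ e^+-e^-=\tfrac12(p^++p^-)(\tau^--\tau^+).\end{gathered}\tag{1.4}$$

We perturb a steady normal shock with constant states $(p_\pm,v_\pm e_1,S_\pm)$. As in Courant and Friedrichs [7], the supersonic inflow and the exit pressure are prescribed:

$$(p,u,S)=(p_-,v_-e_1,S_-)\ \text{ at }x=-L,\qquad p=p_+\ \text{ at }x=L.\tag{1.5}$$

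The question in both problems is whether losses at the boundaries alone prevent new singularities for all time. Table 1 summarizes the situation.

| | One dimension | Several dimensions, earlier work | This paper |
|---|---|---|---|
| Smooth flow | exponential stability | exponential stability under extra structure | all strictly dissipative conditions |
| Shock in a duct or nozzle | global stability | stability for a short time | global stability in a straight duct |

*Table 1: Stability of equilibria.*

For $d=1$, dissipative boundary conditions give global existence and exponential decay, by the work of Greenberg and Li [11], Qin [19], and Coron, Bastin and d'Andréa-Novel [6]; see also [2]. For $d\ge2$, linear systems have been stabilized with weighted Lyapunov functions, under a matrix inequality [14] or with interior relaxation [26]. Very recently, Yang [25] obtained exponential stabilization of quasilinear systems under structural hypotheses, such as ellipticity of the spatial operator on a smooth bounded domain. No theorem giving exponential decay for the linearized problem can cover subsonic gas flow in a channel (Proposition 2.7).

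Short-time stability of multidimensional shocks is due to Majda [17] and Blokhin (see [4]); see also Métivier [18] and, for potential flow in a nozzle, [8]. The published global results for shocks in nozzles concern one-dimensional models or symmetric flows [16, 24, 22, 20]. Ginsberg and Rodnianski [10] proved global stability of expanding irrotational shocks, where dispersion helps. Relative entropy gives stability of planar shocks within a class of vanishing viscosity limits [5], without persistence of regularity. In a straight duct even the steady problem is degenerate, since the shock can stand anywhere [9]. To our knowledge, global asymptotic stability was open for both problems as posed here.

Three features separate them from the one-dimensional theory.

- Waves can travel across the channel and never reach its ends. Decay is therefore bought with derivatives.
- Nothing is regularizing, so the highest derivatives must stay bounded although they do not decay at any rate.
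- In Problem II the shock is a free boundary whose final position is unknown.

Our strategy comes from the work of Lasiecka, Pokojovy and Wan [15] on thermoelastic plates. They differentiate in directions that preserve the boundary conditions and spread a partial dissipation to all unknowns by an observability estimate. They then close the argument with two coupled barriers, one for a high energy that is only bounded and one for a low energy that is small. We adapt this scheme to observability with a loss of derivatives, which brings it close to the two-tier method of Guo and Tice [13]. Such losses are familiar for linear damped waves [1]. At the shock we use Blokhin's reduction to a wave equation for the pressure, with its matrix energy [4], and Morawetz multipliers.

Curved side walls, characteristic ends and non-constant equilibria are not treated. We do not optimize the regularity indices.

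Section 2 states the results. Section 3 transforms the equations, and Section 4 recalls the local theory. Section 5 proves global existence and decay. The Appendix shows in what sense the results are sharp.

## 2 Main Results

Throughout, $\|\cdot\|$ is the $L^2$ norm in space, $\partial$ stands for all space-time derivatives, and $\bar\partial=(\partial_t,\partial_y)$ for the tangential ones.

For Problem II, fix $\chi\in C_c^\infty(-L,L)$ with $\chi=1$ on $[-L/2,L/2]$, and let $\Phi_z$ be the flow of $\chi\partial_x$. On $\Omega_-=(-L,0)\times Y$ and $\Omega_+=(0,L)\times Y$ define

$$U^\pm(t,x,y)=(p,u,S)^\pm\big(t,\Phi_{\varphi(t,y)}(x),y\big)-(p_\pm,v_\pm e_1,S_\pm).$$

We write $U=(U^-,U^+)$, and norms of $U$ are summed over both sides. The shock becomes $\Sigma=\{x=0\}$, and the exit is $\Sigma_L=\{x=L\}$.

**Definition 2.1.** A solution is *smooth* if $U$ (on each side) and $\varphi$ are $C^\infty$ up to the boundary. Smooth data are *compatible* if the time derivatives at $t=0$, computed from the equations, satisfy all time-differentiated boundary and jump conditions. The energy at level $k$ is

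$$E_k(t)=\sum_{|\gamma|\le k}\|\partial^\gamma U(t)\|^2.$$

For example, smooth perturbations supported away from the ends and from the shock are compatible.

**Assumption 2.2.** The maps $A_j$, $F$ and $g:\mathbb R^{2n}\to\mathbb R^n$ are smooth near $0$. With $\bar A_j=A_j(0)$:

1. The matrices $A_j$ are symmetric, $\bar A_0>0$, and $\bar A_1$ is invertible.
2. $F(0)=0$ and $F'(0)V\cdot V\le0$ for all $V$. The case $F=0$ is allowed.
3. $g(0)=0$, $g'(0)$ has rank $n$, and the form $\bar A_1V_L\cdot V_L-\bar A_1V_0\cdot V_0$ is positive definite on $\{(V_0,V_L)\in\ker g'(0)\}$.

**Theorem 2.3 (Boundary stabilization).** *Let Assumption 2.2 hold, and put $m=n$ and $s=6m+2\lfloor d/2\rfloor+4$. For every $\Lambda>0$ there is $\delta>0$ with the following property. If smooth compatible data satisfy*

$$E_s(0)\le\Lambda^2,\qquad\|U^0\|\le\delta,\tag{2.1}$$

*then Problem I has a unique global smooth solution. With $C$ independent of the data,*

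$$E_{s-jm}(t)\le C(1+t)^{-j}E_s(0)\qquad(j\ge0,\ s-jm\ge2).\tag{2.2}$$

*Moreover, $E_k(t)=O(t^{-j})$ as $t\to\infty$ for all $k$ and $j$.*

Condition 3 can always be met by setting the incoming characteristic variables to zero. Thus every equilibrium satisfying conditions 1 and 2 can be stabilized from the boundary. For a gas, the usual reservoir and back-pressure conditions suffice.

**Corollary 2.4 (Subsonic flow).** *Consider a constant state $(\bar p,\bar ve_1,\bar S)$ of (1.3) with $0<\bar v<\bar c$. Prescribe the entropy, the total enthalpy $\frac12|u|^2+e+p\tau$ and the transverse velocity at $x=0$, and the pressure at $x=L$, all at their equilibrium values. Then the conclusions of Theorem 2.3 hold with $n=d+2$.*

For the shock, let $M=v_+/c_+$ and $R=\rho_+/\rho_-$. Let $\Gamma=\tau\vartheta^{-1}\partial_Sp|_\tau$ be the Grüneisen coefficient of the downstream state.

**Assumption 2.5.** $d\in\{2,3\}$, $v_->c_-$, $0<M<1$, $R>1$, $\Gamma>0$, and

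$$(1+\Gamma)M^2(R-1)<1.\tag{2.3}$$

Inequality (2.3) is Majda's uniform stability condition. It holds for every shock in a polytropic ideal gas, whatever its strength [17], [3, Chapter 15].

**Theorem 2.6 (Stability of the normal shock).** *Let Assumption 2.5 hold, and put $m=1$ and $s=12$. For every $\Lambda>0$ there is $\delta>0$ with the following property. If smooth compatible data satisfy (2.1) and $\|\varphi^0\|_{W^{1,\infty}}\le\delta$, then Problem II has a unique global smooth solution with a single shock. It satisfies (2.2). There is a constant $x_\infty$, which tends to $0$ with $\delta$, such that*

$$E_k(t)+\|\varphi(t)-x_\infty\|_{C^k(Y)}=O(t^{-j})\qquad\text{for all }k\text{ and }j.$$

If the data are symmetric under reflection in the walls of a rectangular duct, then so is the solution, by uniqueness. Both results on gas flow therefore apply to such data in a rectangular duct with slip walls.

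**Proposition 2.7 (Sharpness).**

1. *The semigroup of the linearized problem in Corollary 2.4 has norm $1$ at every time. The same holds for any other boundary condition as in Assumption 2.2.*
2. *The rates (2.2) with $m=1$ are optimal for the linearization of Problem II.*
3. *If $1/(1+\Gamma)<M^2(R-1)<2/\Gamma$, that linearization has exponentially growing solutions. This range contains all weakly stable shocks off the threshold in (2.3).*

## 3 Equivalent Transformation

In this section the solution is smooth and close to equilibrium in $L^\infty$.

For Problem I, set $\varphi=\psi=0$ and $Z=U$. For Problem II, let $x_*$ be a small constant, to be chosen later, and set

$$\psi=\varphi-x_*,\qquad Z=(U,\psi_t,\nabla'\psi).$$

We use $\Phi_{x_*}(x)$ as the new axial coordinate. This time-independent change alters $E_k$ by bounded factors, and the physical position is obtained from the new coordinate by applying $\Phi_\psi$. Only the lengths of the two subintervals and the position of $\chi$ depend on $x_*$. All constants below are uniform in $x_*$, so we write the formulas for $x_*=0$.

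The physical derivatives become $(\Phi_\psi')^{-1}\partial_1$ and $\partial_j-\chi\,\partial_j\psi\,\partial_1$ for $j\ne1$. In both problems, therefore,

$$\mathcal LU:=\sum_j\bar A_j\partial_jU-F'(0)U=\sum_jK_j\partial_jU+\mathcal Q_0.\tag{3.1}$$

Here $\bar A_1$ is invertible, the $K_j$ are symmetric, and $F=0$ in Problem II. We use two conventions:

- $K$, with or without indices, is a smooth function of $(x,\psi,Z)$ vanishing at $(\psi,Z)=0$.
- $\mathcal Q_j$ is a smooth function $G(x,\psi,\zeta)$ of $\zeta=(\partial^\gamma Z)_{|\gamma|\le j}$ with $G(x,\psi,0)=0$ and $\partial_\zeta G(x,0,0)=0$.

For Problem II, choose units with $\rho_+=c_+=1$ and write $U^+=(q,w_1,w',\sigma)$. Put

$$\beta^2=1-M^2,\quad J=M(R-1),\quad\Theta=1-\tfrac12\Gamma M^2(R-1),\quad\varkappa=\frac{2\Theta J}{R\beta^2},$$

$$a=\frac{2\Theta-\beta^2}{2M\Theta},\qquad b=\frac{MR}{2\Theta},\qquad\alpha=a-b=\frac{1-(1+\Gamma)M^2(R-1)}{2M\Theta}.$$

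By (2.3), the numbers $\Theta,\varkappa,b,\alpha$ are positive. Also $MJ/\varkappa=b\beta^2$.

**Lemma 3.1 (Jump conditions).** *On $\Sigma$, up to linear functions of $U^-$ and terms $\mathcal Q_0$,*

$$q=-\varkappa\psi_t,\qquad w_1=-aq,\qquad w'=J\nabla'\psi,\qquad\sigma=\mathrm{const}\cdot q.\tag{3.2}$$

*Moreover, $(\psi_t,\nabla'\psi)=\mathcal G(U^-|_\Sigma,U^+|_\Sigma)$ with $\mathcal G$ smooth and $\mathcal G(0)=0$.*

*Proof.* At equilibrium $\mu=M$, $\tau_-=R$ and $\tau_+=1$. Linearize (1.4) with the upstream state fixed, denoting variations by a dot. Then $\dot\mu=-\psi_t/R$, and

$$q+M^2\dot\tau=2J\dot\mu,\qquad\vartheta\sigma=\tfrac12(R-1)(q+M^2\dot\tau),\qquad\dot\tau=-q+\Gamma\vartheta\sigma.$$

This system is uniquely solvable and gives $\beta^2q=2\Theta J\dot\mu$. From $u^+=u^--\mu^{-1}(p^+-p^-)\mathbf n$ we get $w_1=(J\dot\mu-q)/M=-aq$ and $w'=J\nabla'\psi$. The implicit function theorem yields (3.2). Applied again, with $\varkappa J\neq0$, it yields $\mathcal G$. ∎

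Let $B_k(t)$ be the sum, over $|\gamma|\le k$, of the squared $L^2(Y)$ norms of the traces of $\partial^\gamma U$ on all boundary faces, including both sides of $\Sigma$. The contributions of $U^\pm$ are denoted by $E_k^\pm$ and $B_k^\pm$. The trace theorem gives $B_{k-1}\le CE_k$. Put

$$\ell_k(t)=\|\psi\|_\infty+\sum_{|\gamma|\le\lceil k/2\rceil}\|\partial^\gamma Z\|_\infty.$$

**Lemma 3.2 (Remainders and normal derivatives).** *Let $k\ge2$ and $\ell_k\le1$.*

*(a) Consider the expressions*

- *$\partial^\gamma\mathcal Q_j$, with $j\in\{0,1\}$ and $|\gamma|+j\le k$;*
- *$[\partial^\gamma,K]\partial^{\gamma'}U$, with $|\gamma'|\in\{1,2\}$ and $|\gamma|+|\gamma'|\le k+1$.*

*Their $L^2$ norms are at most $C\ell_k(E_k+B_k)^{1/2}$ in the interior and $C\ell_kB_k^{1/2}$ on the boundary. The interior bound improves to $C\ell_kE_k^{1/2}$ if $(\psi_t,\nabla'\psi)$ enters with at most $k-1$ derivatives.*

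*(b) On each side and for $j\le k$,*

$$E_j^\pm\le C\sum_{|\nu|\le j}\|\bar\partial^\nu U^\pm\|^2+C\ell_k^2E_j.$$

*Likewise, the contribution of each face to $B_k$ is bounded by the tangential derivatives on that face, up to $C\ell_k^2B_k$.*

*Proof.* Use the chain rule and Taylor's formula. Each term in (a) is a product of at least two factors among $\psi$ and the derivatives of $Z$, with at least one of the latter. No factor has order above $k$, and at most one has order above $\lceil k/2\rceil$. So the term is pointwise at most $C\ell_k\sum_{|\gamma|\le k}|\partial^\gamma Z|$. By Lemma 3.1, derivatives of $(\psi_t,\nabla'\psi)$ are bounded by traces of derivatives of $U$ of no higher order. This proves (a).

For (b), solve (3.1) for $\bar A_1\partial_xU$, differentiate at most $j-1$ times, and induct on the number of $x$-derivatives. ∎

Next we isolate the downstream pressure. Let $|\cdot|_\Sigma$ be the $L^2(\Sigma)$ norm, and let

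$$N=\beta^2\partial_x-M\partial_t,\qquad\Box=\partial_t^2-N^2-\beta^2\Delta'=\beta^2\big[(\partial_t+M\partial_x)^2-\Delta\big].$$

**Lemma 3.3 (Reduced problem).** *With symmetric coefficients $K_{ij}$,*

$$\Box q=\sum_{i,j}K_{ij}\partial_i\partial_jq+\mathcal Q_1\quad\text{in }\Omega_+.\tag{3.3}$$

*On $\Sigma$, up to a linear function of $\bar\partial U^-$,*

$$Nq=aq_t+MJ\Delta'\psi+\mathcal Q_1.\tag{3.4}$$

*If $\ell_k\le1$ and $f=\bar\partial^\nu q$ with $|\nu|\le k-2$, then*

$$|Nf_t-\alpha f_{tt}-bN^2f|_\Sigma^2\le C(B_k^-+\ell_k^2B_k),\tag{3.5}$$

$$f=0\ \text{ on }\Sigma_L,\qquad|N^2f|_{\Sigma_L}^2\le C\ell_k^2B_k.\tag{3.6}$$

*Proof.* System (1.3) implies

$$D\Big(\frac{Dp}{\rho c^2}\Big)-\operatorname{div}\frac{\nabla p}\rho=\operatorname{tr}\big[(\nabla u)^2\big].$$

In the new coordinates this is (3.3). Up to $\mathcal Q_1$, the first two components of (3.1) read

$$q_t+Mq_x+\partial_xw_1+\nabla'\!\cdot w'=0,\qquad\partial_tw_1+M\partial_xw_1+q_x=0.$$

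Eliminating $\partial_xw_1$ gives $Nq=M\nabla'\!\cdot w'-\partial_tw_1$. With (3.2), this is (3.4).

Differentiate (3.4) in $t$ and use $\psi_t=-q/\varkappa$. The linear part becomes $Nq_t=aq_{tt}-b\beta^2\Delta'q$. Substitute $\beta^2\Delta'q=q_{tt}-N^2q$ from (3.3), apply $\bar\partial^\nu$, and use Lemma 3.2. This proves (3.5). Finally, (3.6) follows from (1.5) and (3.3). ∎

## 4 Local Well-Posedness

We quote two published results.

**(i)** Consider a quasilinear symmetric hyperbolic system with a non-characteristic boundary and a linear, maximally dissipative boundary condition. Smooth compatible data generate a unique smooth local solution. It can be continued as long as it stays in a compact set of admissible states and is bounded in $W^{1,\infty}$ [21], [23], [12].

**(ii)** The same holds for piecewise smooth solutions with a uniformly stable shock. The $W^{1,\infty}$ bound is then required of $U^\pm$ and $(\varphi_t,\nabla'\varphi)$ [17], [18, Section 4].

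Finite speed of propagation reduces both problems to (i), (ii) and the Cauchy problem.

In Problem I, near the ends, use the unknown $(U(x),U(L-x))$, which makes (1.2) a condition on a single face. Then straighten the manifold $\{g=0\}$ by a change of unknowns. This preserves symmetry, and Assumption 2.2 makes the boundary condition maximally dissipative for small states.

In Problem II, both conditions in (1.5) are maximally dissipative, as the fluxes in Lemma 5.3 show. The shock is uniformly stable by (2.3). We obtain the following statement.

**Proposition 4.1.** *There is $\varepsilon_0>0$ such that smooth compatible data with $\|Z\|_\infty+\|\varphi\|_\infty<\varepsilon_0$ at $t=0$ generate a unique smooth solution on a maximal interval $[0,T_{\max})$ on which this inequality persists. If $T_{\max}<\infty$, then*

$$\sup_{t<T_{\max}}(\|Z\|_\infty+\|\varphi\|_\infty)=\varepsilon_0\qquad\text{or}\qquad\sup_{t<T_{\max}}E_s=\infty.$$

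## 5 Global Existence and Long-Time Behavior: Proof of Theorems 2.3 and 2.6

Fix $k\ge2$ and write $\ell=\ell_k$. In Lemmas 5.1–5.4 we assume $\ell\le\varepsilon_k$, where the thresholds $\varepsilon_k\le1$ are small and decrease with $k$. The constants $c,C>0$ may depend on $k$, but not on the solution or the time interval.

Let $V=\bar\partial^\nu U$ with $|\nu|\le k$, and let $\theta\in\{0,1\}$. Differentiate (3.1) and multiply by $2e^{-\theta x}V$. By symmetry and Lemma 3.2, on each side,

$$\begin{aligned}\frac d{dt}\int e^{-\theta x}(\bar A_0-K_0)V\cdot V&+\theta\int e^{-\theta x}\bar A_1V\cdot V\\&+\Big[e^{-\theta x}\int_Y\bar A_1V\cdot V\Big]_{\rm left}^{\rm right}\le C\ell(E_k+B_k).\end{aligned}\tag{5.1}$$

**Lemma 5.1 (Energy inequality).** *In Problem I there is a functional $\mathcal F$ with $cE_k\le\mathcal F\le CE_k$ and*

$$\mathcal F'+cB_k\le C\ell E_k.$$

*Proof.* Let $V_\partial=(V|_{x=0},V|_{x=L})$. By Assumption 2.2, the flux in (5.1) with $\theta=0$ is at least $c|V_\partial|^2-C|g'(0)V_\partial|^2$. Differentiating (1.2) bounds the last term by $C\ell^2B_k$. Sum over $\nu$, use Lemma 3.2(b), and absorb $C\ell B_k$. ∎

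The next lemma carries the dissipation from the boundary into the channel.

**Lemma 5.2 (Observability with loss of derivatives).** *In Problem I, if $k\ge n+2$ and $t_2\ge t_1+2$, then*

$$\int_{t_1+1}^{t_2-1}E_{k-n}\,dt\le C\sup_{[t_1,t_2]}E_k+C\int_{t_1}^{t_2}(B_k+\ell^2E_k)\,dt.$$

*Proof.* *Step 1: An ODE estimate.* Let $v'=\lambda v+h$ on $(0,L)$, with $\lambda\in\mathbb C$. Integrate from $0$ if $\operatorname{Re}\lambda\le0$, and from $L$ otherwise. This gives

$$\|v\|_{L^2}\le C(|v(0)|+|v(L)|+\|h\|_{L^2}),$$

with $C$ independent of $\lambda$.

Now let $v'=\mathsf Gv+h$, where $\mathsf G$ is any complex $n\times n$ matrix. By Schur's theorem, a unitary change of basis makes $\mathsf G$ upper triangular. Apply the scalar estimate to the components, from the last to the first. Each step costs at most a factor $C(1+|\mathsf G|)$, so

$$\|v\|_{L^2}\le C(1+|\mathsf G|)^{n-1}\big(|v(0)|+|v(L)|+\|h\|_{L^2}\big).\tag{5.2}$$

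*Step 2: The linear operator.* Let $V$ be smooth and compactly supported in time. Take the Fourier transform in $(t,y)$, with dual variable $\zeta$. Then

$$\partial_x\hat V=\mathsf G(\zeta)\hat V+\bar A_1^{-1}\widehat{\mathcal LV},\qquad|\mathsf G(\zeta)|\le C(1+|\zeta|).$$

By (5.2) and Plancherel's theorem,

$$\|V\|_{L^2(\mathbb R\times\Omega)}\le C\sum_{|\nu'|\le n-1}\Big(\|\bar\partial^{\nu'}\mathcal LV\|_{L^2(\mathbb R\times\Omega)}+\|\bar\partial^{\nu'}V\|_{L^2(\mathbb R\times\partial\Omega)}\Big).$$

*Step 3: The nonlinear problem.* Take $V=\phi(t)\bar\partial^\nu U$ with $|\nu|\le k-n$. Here $\phi\in C_c^\infty(t_1,t_2)$ equals $1$ on $[t_1+1,t_2-1]$ and has derivatives bounded independently of $t_1,t_2$. Interior terms containing a derivative of $\phi$ are supported in two unit time intervals and contribute $C\sup E_k$. The right side of (3.1) is a $\mathcal Q_1$ and is differentiated at most $k-1$ times, so it contributes $C\int\ell^2E_k$. The traces contribute $C\int B_k$. Lemma 3.2(b) completes the proof. ∎

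For the shock, both estimates are obtained together, with a loss of one derivative.

**Lemma 5.3 (Energy observability at the shock).** *In Problem II there is a functional $\mathcal F$ with $cE_k\le\mathcal F\le CE_k$ and*

$$\mathcal F'+c(B_k+E_{k-1})\le C\ell E_k.$$

*Proof.* Below, $f$ runs over the functions $\bar\partial^\nu q$ with $|\nu|\le k-2$. Put

$$P=\sum_f\sum_{|\gamma|\le2}\|\partial^\gamma f\|^2,\qquad\mathrm{Err}=\ell(E_k+B_k)+E_k^-+B_k^-.$$

We repeatedly use

$$\int_{\Omega_+}Nh=\beta^2\int_{\Sigma_L}h-\beta^2\int_\Sigma h-M\frac d{dt}\int_{\Omega_+}h.\tag{5.3}$$

*Step 1: Quasilinear terms.* Let $h,\tilde h$ be constant-coefficient derivatives of $q$ of order at most $k-1$. By (3.3), $\Box h=\sum K_{ij}\partial_i\partial_jh$ up to a remainder covered by Lemma 3.2. Since $K_{ij}$ is symmetric,

$$\begin{aligned}&\sum K_{ij}(\partial_i\partial_jh\,\partial_l\tilde h+\partial_i\partial_j\tilde h\,\partial_lh)\\&\qquad=\sum K_{ij}\big[\partial_i(\partial_jh\,\partial_l\tilde h+\partial_j\tilde h\,\partial_lh)-\partial_l(\partial_ih\,\partial_j\tilde h)\big].\end{aligned}$$

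Also $|K_{ij}|+|\partial K_{ij}|\le C\ell$. Integrate by parts against any smooth weight depending on $x$. The integrals of $\partial_l\tilde h\,\Box h+\partial_lh\,\Box\tilde h$ and of $h\,\Box h$ then have the form

$$r'+O\big(\ell(E_k+B_k)\big),\qquad|r|\le C\ell E_k.\tag{5.4}$$

*Step 2: An energy for the pressure.* Let

$$W=(f_t,Nf),\qquad\mathsf H=\begin{pmatrix}\alpha&-\kappa\\-\kappa&b\end{pmatrix},$$

where $\kappa>0$ is small, so that $\mathsf H>0$. Write $|V|_{\mathsf H}^2=V\cdot\mathsf HV$ and $\Pi=W_t\cdot\mathsf HNW$. Define

$$F_0=\sum_f\int_{\Omega_+}\Big(\tfrac12\big(|W_t|_{\mathsf H}^2+|NW|_{\mathsf H}^2+\beta^2|\nabla'W|_{\mathsf H}^2\big)+M\Pi\Big).$$

Since $M<1$, $F_0$ is equivalent to $\sum_f\|\partial W\|^2$. By (5.3),

$$F_0'+\beta^2\sum_f\Big(\int_\Sigma\Pi-\int_{\Sigma_L}\Pi\Big)=\sum_f\int W_t\cdot\mathsf H\,\Box W,$$

and the right side has the form (5.4).

With $(X_0,X_1,X_2)=(f_{tt},Nf_t,N^2f)$, we have

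$$\Pi=X_1(\alpha X_0+bX_2)-\kappa X_1^2-\kappa X_0X_2.$$

On the exit, (3.6) gives $-\int_{\Sigma_L}\Pi\ge-C\ell B_k$. On the plane $X_1=\alpha X_0+bX_2$,

$$\Pi=\Big(1-\kappa-\frac\kappa{4\alpha b}\Big)X_1^2+\frac\kappa{4\alpha b}(\alpha X_0-bX_2)^2.$$

This is positive definite on the plane for small $\kappa$, because $\alpha,b>0$. Here Majda's condition is used. Put $\mathcal X=\sum_f\sum_i|X_i|_\Sigma^2$. By (3.5),

$$(F_0-r_0)'+c\,\mathcal X\le C\,\mathrm{Err},\qquad|r_0|\le C\ell E_k.\tag{5.5}$$

*Step 3: Coercivity.* We claim that

$$P\le C(F_0+E_k^-+\ell E_k).\tag{5.6}$$

The functional $F_0$ controls $\partial f_t$ and $\partial Nf$. By (3.3) it also controls $\Delta'f$, up to $C\ell^2E_k$, and hence all second derivatives of $f$. Poincaré's inequality from the exit controls $f_t$ and $\nabla'f$.

Apply $\bar\partial^\nu$ to (3.4) and integrate over $Y$, which removes $\Delta'\psi$. This yields

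$$\Big|\int_\Sigma Nf\Big|^2\le C\big(|f_t|_\Sigma^2+E_k^-+\ell^2E_k\big).\tag{5.7}$$

With the bound on $\partial Nf$, this controls $Nf$. It then controls $f_x$ and $f$, which proves (5.6).

*Step 4: The remaining traces of the pressure.* Write $G_1\preceq G_2$ if

$$G_1\le CG_2+C\,\mathrm{Err}+r'\quad\text{for some }r\text{ with }|r|\le C(P+\ell E_k).$$

This relation is transitive. Let $h$ be $f$ or a first derivative of $f$. Apply (5.3) to $(1+x)h^2$ and to $(L-x)h^2$, and use Young's inequality. We get

$$\begin{aligned}\|h\|^2+|h|_\Sigma^2&\preceq\|Nh\|^2&&\text{if }h=0\text{ on }\Sigma_L,\\\|h\|^2&\preceq\|Nh\|^2+|h|_\Sigma^2&&\text{in general.}\end{aligned}\tag{5.8}$$

Let $\xi=(L-x)/\beta^2$, so that $N\xi=-1$. Up to a divergence in $y$,

$$\begin{aligned}(\tfrac12h-\xi Nh)\Box h={}&\partial_t(\tfrac12hh_t-\xi h_tNh)+(Nh)^2\\&+N\Big(\tfrac\xi2\big(h_t^2+(Nh)^2-\beta^2|\nabla'h|^2\big)-\tfrac12hNh\Big).\end{aligned}$$

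Take $h=f_t$, $Nf$ or $\partial_jf$ with $j\ge2$. The only term on the exit is a multiple of $\int_{\Sigma_L}hNh$. By (3.6), it is zero or $O(\ell B_k)$. Thus (5.3) and (5.4) give

$$\|Nh\|^2+|\nabla'h|_\Sigma^2\preceq|h_t|_\Sigma^2+|Nh|_\Sigma^2+|h|_\Sigma|Nh|_\Sigma.\tag{5.9}$$

Put $\mathcal N(h)=\|h\|^2+\|Nh\|^2+|h|_\Sigma^2+|\nabla'h|_\Sigma^2$. For $h=f_t$ and $h=\partial_jf$, combine (5.9) with the first line of (5.8) and absorb $|h|_\Sigma^2$. For $h=Nf$, use instead Poincaré's inequality on $Y$, estimate (5.7) and the second line of (5.8). In order, we obtain

$$\mathcal N(f_t)\preceq\mathcal X,\qquad\mathcal N(Nf)\preceq\mathcal X+\mathcal N(f_t),\qquad\mathcal N(\partial_jf)\preceq\mathcal N(f_t)+\mathcal N(Nf).$$

Together with (5.8) for $h=f$, these show that

$$\mathcal P:=\sum_f\Big(\sum_{|\gamma|\le2}|\partial^\gamma f|_\Sigma^2+\sum_{|\gamma|\le1}\|\partial^\gamma f\|^2\Big)\preceq\mathcal X.$$

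Add a small multiple of this inequality to (5.5). In view of (5.6), we get a functional $F_1$ with

$$F_1'+c\,\mathcal P\le C\,\mathrm{Err},\qquad-C(E_k^-+\ell E_k)\le F_1\le CE_k.\tag{5.10}$$

*Step 5: Velocity and entropy.* By (3.2), the tangential derivatives of $q,w_1,\sigma$ of order at most $k$ are bounded in $L^2(\Sigma)$ by $C(\mathcal P+\mathrm{Err})^{1/2}$.

The same bound holds for $w'$, whose linear part is $J\nabla'\psi$. If the derivative contains $\partial_t$, use $\psi_t=-q/\varkappa$. Otherwise use (3.4) and

$$\|\nabla'\psi\|_{H^k(Y)}\le C\|\Delta'\psi\|_{H^{k-1}(Y)}.$$

Downstream, for $V=\bar\partial^\nu U^+$,

$$\bar A_1V\cdot V=M|V|^2+2\,\bar\partial^\nu q\,\bar\partial^\nu w_1\ge\tfrac M2|V|^2-\tfrac2M|\bar\partial^\nu q|^2.$$

On the exit this form equals $M|V|^2$. Sum (5.1) over $\nu$, with $\theta=0$ for $|\nu|=k$ and $\theta=1$ for $|\nu|<k$. Call the resulting energy $F^+$. By Lemma 3.2(b),

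$$(F^+)'+c(B_k^++E_{k-1}^+)\le C(\mathcal P+\mathrm{Err}).\tag{5.11}$$

Upstream, $\bar A_1>0$ because $v_->c_-$, and $V=0$ at the inlet. Summing (5.1) with $\theta=1$ gives an energy $F^-$ with

$$(F^-)'+c(B_k^-+E_k^-)\le C\ell(E_k+B_k).\tag{5.12}$$

*Step 6: Conclusion.* Let $\mathcal F=F^-+\delta_1F_1+\delta_1^2F^+$. Choose first $\delta_1$ and then $\varepsilon_k$ small. By Lemma 3.2(b) and (5.10), $\mathcal F$ is equivalent to $E_k$. Adding (5.10)–(5.12) with these weights absorbs $\mathcal P$, the upstream terms and $\ell B_k$. ∎

From now on the two problems are treated together, with $m=n$ in Problem I and $m=1$ in Problem II.

**Lemma 5.4 (Conditional decay).** *Suppose that $\ell_k\le\varepsilon_k$ on $[t_1,t_2]$ and $\int_{t_1}^{t_2}\ell_k\,dt\le1$. Then*

$$E_{k-jm}(t_2)\le C(1+t_2-t_1)^{-j}E_k(t_1)\qquad(j\ge0,\ k-jm\ge2).$$

*Proof.* The hypotheses pass to subintervals and to lower levels. Lemma 5.1 or 5.3 and Gronwall's inequality give

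$$\sup_{[t_1,t_2]}E_k+\int_{t_1}^{t_2}B_k\le CE_k(t_1).$$

This is the case $j=0$. It also settles $j=1$ when $t_2-t_1\le3$.

Otherwise, Lemma 5.2 or 5.3 gives $\int_{t_1+1}^{t_2-1}E_{k-m}\le CE_k(t_1)$. By the case $j=0$ at level $k-m$, this integral is at least $c(t_2-t_1-2)E_{k-m}(t_2)$. This proves the case $j=1$. For general $j$, divide $[t_1,t_2]$ into $j$ equal parts and iterate. ∎

**Proof of Theorems 2.3 and 2.6.** Let $r=s-3m$ and $d_0=\lfloor d/2\rfloor+1$. The choice of $s$ ensures that

$$\lceil(k+1)/2\rceil+d_0\le k-3m\qquad\text{for all }k\ge s.\tag{5.13}$$

*Step 1: The low energy is initially small.* Let $U^j=\partial_t^jU(0)$, so that $\|U^j\|_{H^{s-j}}\le\Lambda$. Differentiate (3.1) in time and estimate products as in Lemma 3.2. This gives

$$\|U^{j+1}\|\le C_\Lambda\sum_{i\le j}\|U^i\|_{H^1}\qquad(j\le s-2).$$

By interpolation and induction on $j$, we have $\|U^j\|_{H^{s-1-j}}\to0$ as $\delta\to0$, uniformly over the data. Hence $E_r(0)\to0$, and Proposition 4.1 applies.

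*Step 2: The low barrier implies the high barrier.* Define

$$\mathcal I(t)=E_r(t)^{1/2}+\int_0^t\big(E_r^{1/2}+t'\|\varphi_t\|_\infty\big)\,dt'.$$

Let $\varepsilon>0$ be small, and suppose $\mathcal I\le\varepsilon$ on $[0,T]$ for some $T<T_{\max}$.

In Problem II, choose $x_*$ to be the mean of $\varphi(T,\cdot)$. Lemma 3.1 and Sobolev's inequality give $\|\varphi_t\|_\infty+\|\nabla'\varphi\|_\infty\le CE_2^{1/2}$. Hence $|x_*|\le\delta+C\varepsilon$, and

$$\|\psi(t)\|_\infty\le CE_2(t)^{1/2}+\int_t^T\|\varphi_t\|_\infty\,dt'.$$

By (5.13), in both problems,

$$\ell_s(t)\le CE_r(t)^{1/2}+\int_t^T\|\varphi_t\|_\infty\,dt'.$$

Fubini's theorem now gives $\sup_{[0,T]}\ell_s+\int_0^T\ell_s\le C\varepsilon$. Fix $\varepsilon$, independently of $T$ and $\Lambda$, so that Lemma 5.4 applies. Then (2.2) holds on $[0,T]$. In particular,

$$E_s(t)\le C\Lambda^2.\tag{5.14}$$

*Step 3: The high barrier improves the low barrier.* Lemma 5.4, at the levels $r$ and $s$, gives

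$$E_r(t)\le C\min\{E_r(0),\ \Lambda^2(1+t)^{-3}\}.$$

In Problem II it also gives

$$\|\varphi_t\|_\infty^2\le CE_2(t)\le C\min\{E_r(0),\ \Lambda^2(1+t)^{-10}\}.$$

Both $(1+t)^{-3/2}$ and $t(1+t)^{-5}$ are integrable. By dominated convergence and Step 1, $\sup_{[0,T]}\mathcal I\to0$ as $\delta\to0$, uniformly in $T$. Choose $\delta$ so that $\mathcal I\le\varepsilon/2$.

By continuity, $\mathcal I\le\varepsilon/2$ and (5.14) hold on all of $[0,T_{\max})$. Also $\|Z\|_\infty+\|\varphi\|_\infty\le\delta+C\varepsilon$, which we may assume is below $\varepsilon_0/2$. Proposition 4.1 yields $T_{\max}=\infty$, and (2.2) holds for all $t$.

*Step 4: Decay of all derivatives.* The mean of $\varphi$ converges to a limit $x_\infty$ with $|x_\infty|\le\delta+C\sup\mathcal I$. From now on take $x_*=x_\infty$.

We show by induction on $k\ge s$ that the hypotheses of Lemma 5.4 hold at level $k$ on some half-line $[t_k,\infty)$. For $k=s$ this follows as in Step 2. If they hold at level $k$, then $E_{k-3m}=O(t^{-3})$. By (5.13),

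$$\ell_{k+1}(t)\le CE_{k-3m}(t)^{1/2}+\int_t^\infty\|\varphi_t\|_\infty\,dt'=O(t^{-3/2}).$$

So they hold at level $k+1$ for large times.

The solution is smooth, so $E_k(t_k)$ is finite. Lemma 5.4 therefore gives decay of every $E_k$ at every polynomial rate. Lemma 3.1 transfers this decay to $\varphi-x_\infty$. ∎

**Proof of Corollary 2.4.** Normalize $\bar\rho=\bar c=1$ and put $M=\bar v$. For $V=(q,w,\sigma)$ we have $\bar A_1V\cdot V=M|V|^2+2qw_1$, and $\bar A_1$ is invertible.

The linearized inlet conditions are $\sigma=0$, $w'=0$ and $q=-Mw_1$. They give $-\bar A_1V\cdot V=M(1-M^2)w_1^2$. The exit condition $q=0$ gives $\bar A_1V\cdot V=M|V|^2$. These are $d+2$ independent conditions, so Assumption 2.2 holds. ∎

**Remark 5.5.** Neither barrier closes on its own. The high energy stays bounded only because $\ell_s$ is integrable in time. That integrability is obtained by spending $3m$ derivatives of the high energy.

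## Appendix A. Proof of Proposition 2.7

Let $D_0=\partial_t+M\partial_x$. The linearized subsonic equations are

$$D_0q+\operatorname{div}w=0,\qquad D_0w+\nabla q=0,\qquad D_0\sigma=0.\tag{A.1}$$

Below, $\eta$ runs over the dual lattice of $Y$, and $|\eta|\to\infty$.

*Step 1: No uniform decay.* Take $0\ne\phi_0\in C_c^\infty(0,L)$, and set

$$\phi=\phi_0(x)\exp\big(i\beta|\eta|(t+Mx/\beta^2)+i\eta\cdot y\big),\qquad U=(-D_0\phi,\nabla\phi,0).$$

Then $U$ vanishes near the boundary, and $\|U(t)\|$ is constant in time and comparable to $|\eta|$. It solves (A.1) up to a residual of modulus $\beta^2|\phi_0''|$ in the first equation. The linear semigroup is contractive. By Duhamel's formula, it maps $U(0)$ to $U(t)+O(t)$. Letting $|\eta|\to\infty$ proves part 1.

*Step 2: Modes of the shock problem.* Let $\Theta>0$ and $\alpha\ne0$. Put $\xi=(L-x)/\beta^2$ and $\xi_0=L/\beta^2$. The function

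$$q=\exp\big(\lambda(t+Mx/\beta^2)+i\eta\cdot y\big)\sin(\omega\xi)$$

vanishes on the exit. It solves $\Box q=0$, with $Nq_t=\alpha q_{tt}+bN^2q$ on $\Sigma$, provided that

$$\lambda^2+\omega^2+\beta^2|\eta|^2=0,\qquad(\alpha-b\omega^2\lambda^{-2})\sin(\omega\xi_0)+\omega\lambda^{-1}\cos(\omega\xi_0)=0.$$

Let $\omega_0=\pi/\xi_0$. By the implicit function theorem, the second equation has a solution analytic in $1/\lambda$:

$$\omega=\omega_0-\frac{\omega_0}{\alpha\xi_0\lambda}+O(\lambda^{-2}).$$

By Rouché's theorem, the first equation then has a root near $i(\beta^2|\eta|^2+\omega_0^2)^{1/2}$. It satisfies

$$\operatorname{Re}\lambda=-\frac{\omega_0^2}{\alpha\xi_0\beta^2|\eta|^2}+O(|\eta|^{-3}).\tag{A.2}$$

Set $U^-=0$ and $\psi=-q|_\Sigma/(\varkappa\lambda)$. Define $w$ and $\sigma$ on $\Sigma$ by (3.2), and extend them by the last two equations of (A.1), which are ODEs in $x$. The residual $D_0q+\operatorname{div}w$ is annihilated by $D_0$, since $\Box q=0$. It vanishes on $\Sigma$, by the computation in Lemma 3.3. It is therefore zero, and we have a solution of the full linearized problem.

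*Step 3: Conclusion.* In the range of part 3 we have $\Theta>0$ and $\alpha<0$, so (A.2) gives growing modes.

If $\alpha>0$, these modes satisfy $E_k(0)\le C|\eta|^{2j}E_{k-j}(0)$, by Lemma 3.2(b) for the linear equations. At time $t=|\eta|^2$, (A.2) then gives $E_{k-j}(t)\ge c\,t^{-j}E_k(0)$. This proves part 2. ∎
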